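\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\p{\partial}
\def\bp{\bar\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\I{{\rm I}}
\def\tr{{\rm tr}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\a{\alpha}
\def\d{\delta}
\def\e{\epsilon}
\def\k{\kappa}
\def\l{\lambda}
\def\o{\theta}
\def\w{\omega}
\def\z{\zeta}
\def\ti{\tilde}
\def\ca{\mathcal{A}}
\def\cd{\mathcal{D}}
\def\cf{\mathcal{F}}
\def\cj{\mathcal{J}}
\def\ck{\mathcal{K}}
\def\cl{\mathcal{L}}
\def\cm{\mathcal{M}}
\def\cu{\mathcal{U}}
\def\fm{\mathfrak{m}}

\begin{document}

\title[Soliton resolution for the Ward equation]
{Singular inner functions and soliton resolution\\ for the Ward equation}
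\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ward equation is an integrable, energy critical wave equation for
maps from $\R^{2,1}$ to $SU(n)$. Dai and Terng constructed all of its
solitons. The soliton resolution conjecture predicts that every
solution of finite energy breaks up into solitons and a linear wave.
We attach to each smooth solution of finite energy a bounded
holomorphic function $a$ on the unit disc, and prove the following:
(i) The distribution of the energy over velocities converges as
$t\to\infty$, and the limit is given explicitly by the Blaschke, outer
and singular factors of $a$. (ii) For smooth compactly supported data
of any size, soliton resolution holds in the energy norm if and only
if $a$ has no singular inner factor. (iii) It holds, with finitely
many solitons, for all compactly supported data of Gevrey class $2$.
(iv) The conjecture is false in the energy space: there are real
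analytic solutions of arbitrarily small energy that have no solitons
and no radiation, and send all their energy in one null direction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ward \cite{W1988} found that the $2+1$ chiral model becomes integrable
when one commutator is added to it. The resulting {\it Ward
equation\/} for $J:\R^{2,1}\to SU(n)$ is
\begin{equation}\label{ward}
(J^{-1}J_t)_t-(J^{-1}J_x)_x-(J^{-1}J_y)_y-[J^{-1}J_t,J^{-1}J_y]=0,
\end{equation}
and its solutions are called {\it Ward maps\/}. Put $u=(t+y)/2$,
$v=(t-y)/2$, $A=J^{-1}J_u$ and $B=J^{-1}J_x$. Then \eqref{ward} reads
$A_v=B_x$, and it is the compatibility condition of the {\it Lax
pair\/}
\begin{equation}\label{lax}
(\l\p_x-\p_u)\psi=A\psi,\qquad (\l\p_v-\p_x)\psi=B\psi.
\end{equation}
A solution $\psi$ that is unitary for real $\l$ is an {\it extended
solution\/}. Write $|M|^2=\tr(M^*M)$, $\nabla=(\p_t,\p_x,\p_y)$, and
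$\|\cdot\|$ for the $L^2$ norm. The energy
$$E(J)=\tfrac12\|\nabla J(t)\|^2$$
is conserved and is invariant under dilations. So the equation is
energy critical, like the wave map equation in two space dimensions.

A {\it Ward soliton\/} is a Ward map of finite energy with an extended
solution that is rational in $\l$ and equals $\I$ at $\l=\infty$. It
is convenient to use the coordinates
$$\z=-y+ix,\qquad \mu=\frac{\l-i}{\l+i},$$
so that the upper half plane becomes the unit disc $\D$, with boundary
$\T$. Put
$$\xi(\mu)=\frac{2\mu}{1+|\mu|^2},\qquad
\nu(\mu)=\frac{1-|\mu|^2}{1+|\mu|^2}=\sqrt{1-|\xi(\mu)|^2}.$$
Ward's $1$-soliton of degree one with pole at $\mu$ moves in the
$\z$-plane with velocity $\xi(\mu)$, and its energy is \cite{W1988}
\begin{equation}\label{one}
4\pi\big(|\l|+|\l|^{-1}\big)\sin(\arg\l)
=\frac{8\pi\,\nu(\mu)}{1-(\Re\xi(\mu))^2}.
\end{equation}
So solitons can be very fast and have very little energy.

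The solitons are well understood. Ward \cite{W1988,W1995}, Ioannidou
\cite{I1996} and Anand \cite{A1997} gave the first examples, and Dai
and Terng \cite{DT} constructed all of them by B\"acklund
transformations and a limiting method. Dunajski and Plansangkate
\cite{DP} explained why the energy of time dependent unitons is
quantized. Less is known about other solutions. Villarroel
\cite{V1990}, Fokas and Ioannidou \cite{FI}, and Dai, Terng and
Uhlenbeck \cite{DTU} developed inverse scattering for small data, and
finitely many solitons are added to such data in \cite{DTU}. Wu
\cite{Wu1,Wu2} solved the Cauchy problem in light cone coordinates for
large data whose eigenfunction has finitely many poles, none of them
real.

The {\it soliton resolution conjecture\/} says that, as $t\to\infty$,
a solution of finite energy is a sum of solitons moving slower than
light, a linear wave, and an error that tends to zero in the energy
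norm. It is known, for instance, for equivariant wave maps \cite{JL},
and along a sequence of times for bounded solutions of the energy
critical wave equation \cite{DJKM}; see \cite{CHS} for a counterexample
to a version with fixed profiles. Whatever modulation of the solitons
or phase correction of the radiation is allowed, the conjecture implies
that
\begin{equation}\label{weak}
\lim_{c\uparrow1}\ \limsup_{t\to\infty}\
\big\|\,|\nabla J(t)|-|\nabla\phi(t)|\,\big\|_{L^2(|\z|\ge ct)}=0
\end{equation}
for some solution $\phi$ of the linear wave equation with finite
energy.

In this paper we identify what obstructs the conjecture for
\eqref{ward}. To each smooth Ward map of finite energy we attach a
holomorphic function $a$ on $\D$ with $|a|\le1$. It is a regularized
determinant of the spatial part of \eqref{lax} at $t=0$. Let $\mu_j$
be its distinct zeros, $n_j$ their multiplicities,
$\xi_j=\xi(\mu_j)$, and $\sigma$ the measure on $\T$ that defines its
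singular inner factor. Put
\begin{gather*}
E_j=\frac{8\pi n_j\nu(\mu_j)}{1-(\Re\xi_j)^2},\qquad
E_{\rm rad}=4\int_0^{2\pi}\log\frac1{|a(e^{i\o})|}\,
\frac{d\o}{\sin^2\o},\\
E_{\rm sing}=8\pi\int_\T\frac{d\sigma(e^{i\o})}{\sin^2\o}.
\end{gather*}
Our results are as follows.

\begin{enumerate}
\item For every smooth Ward map of finite energy, the energy density
in the variable $\z/t$ converges as $t\to\infty$. The limit consists
of atoms of mass $E_j$ at the velocities $\xi_j$ and of the two
measures on $\T$ that define $E_{\rm rad}$ and $E_{\rm sing}$. In
particular $E(J)=\sum E_j+E_{\rm rad}+E_{\rm sing}$, and \eqref{weak}
can hold only if $\sigma=0$ (Theorem \ref{dist}).

\item If the data are smooth and compactly supported, there are Ward
solitons $J_j$ of energy $E_j$ and a linear wave $\phi$ of energy
$E_{\rm rad}$ such that, for every $N$,
\begin{equation}\label{res}
\lim_{t\to\infty}\tfrac12\Big\|\nabla J-\sum_{j\le N}\nabla J_j
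-\nabla\phi\Big\|^2=\sum_{j>N}E_j+E_{\rm sing}.
\end{equation}
So soliton resolution holds if and only if $\sigma=0$ (Theorem
\ref{main}). No smallness, symmetry or spectral condition is assumed.

\item If the data are moreover of Gevrey class $2$, then $a$ has
finitely many zeros and $\sigma=0$. So soliton resolution holds for all
such data (Corollary \ref{gev}).

\item There are real analytic Ward maps of arbitrarily small energy
with $E(J)=E_{\rm sing}>0$. They violate \eqref{weak}, so the
conjecture is false in the energy space (Theorem \ref{counter}).
\end{enumerate}

We do not know whether $\sigma\ne0$ can occur for $C^\infty$ data of
compact support, and we prove \eqref{res} only for compactly supported
data.

The main tool is an exact identity (Theorem \ref{ident}). It expresses
the retarded potential of $|J_x|^2$ at a point through the initial data
in its backward light cone, and at timelike infinity this expression
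tends to $-\pi\log|a|$. Several ingredients come from elsewhere.
Holomorphic discs and the factorization of positive loops were used for
the self-dual Yang-Mills equation by Mason \cite{Mas}, and global
existence (Theorem \ref{poisson}) rests on the same mechanism. The
boundary value problem and the functional of sections 2 and 3 are
Donaldson's \cite{Don}. Their relation to determinants goes back to
Polyakov and Wiegmann \cite{PW} and Quillen \cite{Qui}. Our identity is
similar in spirit to the formula for the length of the Higgs field of a
Euclidean monopole \cite{W1981}. The use of the canonical factorization
in sum rules is familiar from Killip and Simon \cite{KS}. The step from
Gevrey regularity to finiteness of the zeros is the argument of
Carleson \cite{Car} and Pavlov \cite{Pav}. Solutions of infinite order
were studied for the nonlinear Schr\"odinger equation in \cite{BLM}.

The sections are arranged as follows. We solve the Cauchy problem in
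section 2 and prove the identity in section 3. The function $a$ is
constructed in section 4, and the distribution of the energy is
computed in section 5. Section 6 treats the boundary behavior of $a$
for compactly supported data, section 7 extracts the solitons and the
radiation, and section 8 gives the counterexample.

\section{A Poisson formula for Ward maps}

In this section we write the solution of the Cauchy problem in terms of
a boundary value problem on $\D$. We write $p=(\z,t)$, $\p=\p_\mu$,
$\bp=\p_{\bar\mu}$ and $\k=2/(1+|\mu|^2)$, so that $\xi=\k\mu$. Put
$$L_1=2\p_{\bar\z}+\mu\p_t,\qquad L_2=\p_t+2\mu\p_\z,\qquad
X=\p_{\bar\z}-\mu^2\p_\z.$$
These vector fields annihilate
$$W_p(\mu)=\z-2t\mu+\bar\z\mu^2.$$
Let $R=(A-iB)/2$ and $\Phi=(R+R^*)/2=-iB/2$. The Lax pair \eqref{lax}
is equivalent to $\cl_1\psi=\cl_2\psi=0$, where
\begin{equation}\label{laxmu}
\cl_1=L_1+(\mu-1)R,\qquad \cl_2=L_2+(\mu-1)R^*.
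\end{equation}
We have $\cl_1-\mu\cl_2=2(X-Q)$ with
\begin{equation}\label{Q}
Q=\tfrac12R-\mu\Phi+\tfrac12\mu^2R^*
=\tfrac14(1-\mu^2)A-\tfrac i4(1-\mu)^2B.
\end{equation}
Note that $\bar\mu Q$ is Hermitian on $\T$.

We will use the following fact several times. Suppose $\Omega_1$ and
$\Omega_2$ belong to the Hardy space $H^2$, and
\begin{equation}\label{real}
\Omega_2=-\mu\,\Omega_1^*\ \text{ on }\T,\qquad \Omega_1(1)=0.
\end{equation}
Comparing Fourier coefficients shows that $\Omega_1=(\mu-1)R$ and
$\Omega_2=(\mu-1)R^*$ for some matrix $R$. Since $\bar\mu L_1=\bar L_2$
on $\T$, the relations \eqref{real} hold for
$\Omega_k=\psi L_k(\psi^{-1})$ whenever $\psi$ is unitary on $\T$ and
equals $\I$ at $\mu=1$.

\begin{lem}[cf. \cite{Don}]\label{dir}
Let $\a:\bar\D\to sl(n,\C)$ be smooth, and let $H$ be a smooth map from
$\T$ to the positive Hermitian matrices of determinant $1$. Then
$$\bp\Psi=\a\Psi\ \text{ in }\D,\qquad \Psi^*H\Psi=\I\ \text{ on }\T$$
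has a smooth solution $\Psi:\bar\D\to SL(n,\C)$, unique up to a constant
right factor in $SU(n)$. When normalized at one point of $\T$, it
depends smoothly on $(\a,H)$. Near a smooth $\a$, the map
$\a\mapsto\Psi$ is also continuous from $L^4$ to $W^{1,4}$.
\end{lem}

\begin{proof}
Holomorphic bundles over a disc are trivial, so the equation has a
smooth invertible solution $\Psi_0$ on $\bar\D$. By \cite[Theorem
8.1.1]{PS}, the loop $H^{1/2}\Psi_0$ equals $kf$, where $k$ is unitary
and $f$ extends to $\bar\D$ as an invertible holomorphic map. Take
$\Psi=\Psi_0f^{-1}$. A holomorphic invertible map that is unitary on
$\T$ is constant, by reflection and Liouville's theorem. This gives
uniqueness and allows us to arrange $\det\Psi=1$. The linearized problem
prescribes $\bp\eta$ in $\D$ and $\eta+\eta^*$ on $\T$, where
$\eta=\Psi^{-1}\d\Psi$. It is uniquely solvable modulo $su(n)$ in
H\"older spaces and in $W^{1,4}$. So the last two claims follow from the
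implicit function theorem.
\end{proof}

Let $\Psi(\a)$ denote the solution with $H=\I$ and $\Psi(1)=\I$.

\begin{cor}\label{fact}
Let $\ca\subset\D$ be a thin closed annulus about a circle $\Gamma$.
Every holomorphic $g:\ca\to SL(n,\C)$ factors uniquely as $g=f\psi$,
where $f$ extends holomorphically inside $\Gamma$, and $\psi$ extends
holomorphically outside $\Gamma$ up to $\T$, is unitary on $\T$, and has
$\psi(1)=\I$. Both factors have values in $SL(n,\C)$, and
$\psi=\cu(g)$ depends smoothly on $g$.
\end{cor}

\begin{proof}
Choose a smooth $SL(n,\C)$-valued $\hat g$ inside $\Gamma$ that equals
$g$ near $\Gamma$. Locally this can be done smoothly in $g$. Let
$\a=-\hat g^{-1}\bp\hat g$ inside $\Gamma$ and $\a=0$ outside. Take
$f=\hat g\Psi(\a)$ and $\psi=\Psi(\a)^{-1}$. Uniqueness follows as
before.
\end{proof}

Given smooth Cauchy data $(J,J_t)$ at $t=0$, form $Q(\z,\mu)$ by
\eqref{Q} and put
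\begin{equation}\label{alpha}
\z_0=\z-t\xi(\mu),\qquad \a_p(\mu)=-\tfrac12t\k^2Q(\z_0,\mu),\qquad
\Psi_p=\Psi(\a_p).
\end{equation}
As $\mu$ runs over $\bar\D$, the point $\z_0$ runs over the base of the
light cone of $p$. We have $W_p(\mu)=\z_0+\mu^2\bar\z_0$, and
\begin{equation}\label{jac}
\p\z_0=-\tfrac12t\k^2,\qquad \bp\z_0=\tfrac12t\k^2\mu^2,\qquad
d^2\z_0=t^2\k^2\nu\,d^2\mu,
\end{equation}
where $d^2$ denotes area measure.

\begin{thm}\label{poisson}
For arbitrary smooth Cauchy data, the formula
$$J(\z,t)=J(\z+t,0)\,\Psi_p(-1)$$
defines the unique smooth solution of \eqref{ward} on $\R^{2,1}$. If
$m(\z,\mu)$ is holomorphic in $\mu$ and solves $Xm=Qm$, then
$m(\z_0,\mu)$ solves $\bp m=\a_pm$, and $\Psi_p^{-1}m(\z_0,\mu)$ is
holomorphic in $\mu$ and solves the Lax pair.
\end{thm}

\begin{proof}
The map $(p,\mu)\mapsto(\z_0,\mu)$ sends $L_1$, $L_2$ and $\bp$ to
$\k X$, $-\k\bar\mu X$ and $\bp-\frac12t\k^2X$. The operators $X-Q$ and
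$\bp$ commute. Hence so do
$$L_1-\k Q(\z_0,\mu),\qquad L_2+\k\bar\mu Q(\z_0,\mu),\qquad\bp-\a_p.$$
Conjugation by $\Psi_p$ turns them into $L_1+\Omega_1$, $L_2+\Omega_2$
and $\bp$. So $\Omega_1,\Omega_2$ are holomorphic in $\mu$. They satisfy
\eqref{real}, because $\Psi_p$ is unitary and $\bar\mu Q$ is Hermitian on
$\T$, and because $Q=0$ and $\Psi_p=\I$ at $\mu=1$. Thus we obtain
commuting operators of the form \eqref{laxmu}, and the statement about
$m$ follows.

At $\mu=-1$ we have $X-Q=i(\p_x+B)$, which annihilates
$J(\cdot,0)^{-1}$. So the new operators annihilate $J^{-1}$ at $\mu=-1$,
with $J$ as in the statement. This means that they are the Lax operators
of $J$, and hence $J$ is a Ward map. At $t=0$ we have $\Psi_p=\I$, so
$J$ and $Q$ take the given values, and then so does $J_t$. Uniqueness is
the usual local energy estimate for semilinear wave equations.
\end{proof}

\section{The action of a disc}

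Next we attach a number $S(\a)$ to the problem of Lemma \ref{dir}, and
compute $S(\a_p)$ for a Ward map. With $\Psi=\Psi(\a)$, put
$$\beta=\p\Psi\,\Psi^{-1},\qquad\gamma=\beta+\a^*,\qquad
\cf=\p\a+\bp\a^*+[\a^*,\a].$$
Then $\cf$ is Hermitian and $\cf=\bp\gamma-[\a,\gamma]$.

\begin{lem}\label{action}
There is a function $S$ on $C^\infty(\bar\D,sl(n,\C))$ with $S(0)=0$ and
\begin{equation}\label{dS}
dS(\d\a)=\Re\int_\D\tr(\d\a\,\gamma)\,d^2\mu.
\end{equation}
It has the following properties:
\begin{enumerate}
\item If $\d\a=\bp\eta-[\a,\eta]$ and the Hermitian part $\eta_H$ of
$\eta$ vanishes on $\T$, then $dS(\d\a)=-\int\tr(\eta_H\cf)\,d^2\mu$.
\item $S\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
We check that \eqref{dS} is a closed form. The term with $\a^*$ is the
differential of $\frac12\|\a\|^2$. For two commuting variations put
$\eta_k=\Psi^{-1}\d_k\Psi$. Then $\d_k\a=\Psi(\bp\eta_k)\Psi^{-1}$ and
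$\d_k\beta=\Psi(\p\eta_k)\Psi^{-1}$. So the exterior derivative of the
other term is
$$\Re\int_\D\tr(\p\eta_1\bp\eta_2-\bp\eta_1\p\eta_2)\,d^2\mu
=\Re\frac i2\oint_\T\tr(\eta_1d\eta_2).$$
This vanishes because the $\eta_k$ are skew-Hermitian on $\T$.

(1) Integration by parts gives
$$\int\tr(\d\a\,\gamma)\,d^2\mu=-\int\tr(\eta\cf)\,d^2\mu
+\frac12\int_\T\tr(\eta\,\mu\gamma)\,d\o.$$
On $\T$ the matrix $\mu\beta-\bar\mu\a=-i\,\p_\o\Psi\,\Psi^{-1}$ is
Hermitian, hence so is $\mu\gamma$. Thus the boundary term is imaginary.

(2) Write $\Psi=e^hk$ with $k$ unitary and $h$ Hermitian, so that $h=0$
on $\T$. Let $\a_s$ correspond to $e^{sh}k$. We have $\gamma=0$ for
unitary $\Psi$, and $k$ can be joined to $\I$ through unitary maps. So
$S(\a_0)=0$ and $\cf(\a_0)=0$. Now $\dot\a_s=\bp h-[\a_s,h]$, and (1)
gives $\dot S=-\int\tr(h\cf)$. Differentiate again and integrate by parts
to get $\ddot S=2\|\dot\a_s\|^2\ge0$. Since $S=\dot S=0$ at $s=0$, we get
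$S(\a_1)\ge0$.
\end{proof}

For a Ward map $J$ let $q=\tr\,\Phi^2=\frac14|J_x|^2$. For $p=(\z_p,T)$
with $T>0$ define
\begin{equation}\label{U}
U(p)=\frac18\int_0^T\int_{|\z-\z_p|<T-t}
\frac{|J_x(\z,t)|^2}{\sqrt{(T-t)^2-|\z-\z_p|^2}}\,d^2\z\,dt.
\end{equation}

\begin{thm}\label{ident}
Every smooth Ward map satisfies
$$U(p)=S(\a_p)+\frac14\int_{|\z-\z_p|<T}
\Big(1-\frac{|\z-\z_p|^2}{T^2}\Big)^{1/2}q(\z,0)\,d^2\z.$$
\end{thm}

\begin{proof}
We move the initial time. For $0\le t<T$ let $\tau=T-t$, evaluate all
fields at $(\z_p-\tau\xi(\mu),t)$, and put $\a=-\frac12\tau\k^2Q$. The
map $(t,\mu)\mapsto(\z_p-\tau\xi(\mu),t,\mu)$ sends $\p_t$ to
$\frac\k2(\bar\mu L_1+L_2)$ and $\bp$ to $\bp-\frac12\tau\k^2X$. Since
$\cl_1,\cl_2$ and $\bp$ commute, so do $\p_t-\eta$ and $\bp-\a$, where
$$\eta=\tfrac12\k(1-\mu)(\bar\mu R+R^*),\qquad\eta_H=\nu\Phi.$$
By Lemma \ref{action} (1), $\frac d{dt}S(\a)=-\int\nu\,\tr(\Phi\cf)\,d^2\mu$.

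To compute $\cf$, introduce the unitary connection
$$D_{\bar\z}=\p_{\bar\z}-\tfrac12R,\qquad D_\z=\p_\z+\tfrac12R^*,\qquad
D_t=\p_t+\tfrac12(R-R^*).$$
Then $\cl_1=2D_{\bar\z}+\mu(D_t+\Phi)$ and $\cl_2=D_t-\Phi+2\mu D_\z$. The
coefficient of $\mu$ in $[\cl_1,\cl_2]=0$ gives
$[D_\z,D_{\bar\z}]=-\frac12D_t\Phi$. Let $D_\mu,D_{\bar\mu}$ be the pull
back of this connection to $\D$, and $f=\frac12\tau\k^2\mu$. Then
$\bp-\a=D_{\bar\mu}-f\Phi$ and $\p+\a^*=D_\mu+\bar f\Phi$. The commutator
of these two operators is $\cf$, so \eqref{jac} gives
$$\cf=\tfrac12\tau^2\k^2\nu\,D_t\Phi+D_\mu(f\Phi)+D_{\bar\mu}(\bar f\Phi).$$
Therefore
$$\tr(\Phi\cf)=\tfrac14\tau^2\k^2\nu\,q_t+2q\,\Re\p f+\Re(f\p q),$$
where $q_t$ is taken at fixed $\z$. Integrate the last term by parts,
and use $\nu\p f-f\p\nu=\frac14\tau\k^2(1+\nu^2)$ and \eqref{jac}, to get
$$\frac d{dt}S(\a)=-\frac14\int_{|\z-\z_p|<\tau}
\Big(\nu q_t+\frac{1+\nu^2}{\tau\nu}\,q\Big)d^2\z.$$
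Here $\nu=(1-|\z-\z_p|^2/\tau^2)^{1/2}$, so
$\p_t\nu=-(1-\nu^2)/(\tau\nu)$. Hence
$$\frac d{dt}\Big(S(\a)+\frac14\int\nu q\,d^2\z\Big)
=-\frac12\int\frac q{\tau\nu}\,d^2\z.$$
The bracket tends to $0$ as $t\to T$. Integrate over $[0,T]$.
\end{proof}

\section{The perturbation determinant}

In this section we find the limit of $S(\a_p)$ at timelike infinity. For
$\mu\in\D$ put $W=\z+\mu^2\bar\z$. Then $X=(1-|\mu|^4)\p_{\bar W}$ and
$\p_\z=\p_W+\bar\mu^2\p_{\bar W}$, and $G=1/(\pi W)$ is a fundamental
solution of $X$.

Let $P\in\cd=C_c^\infty(\C,sl(n,\C))$. On a disc containing the support
of $P$, the operator $Kf=G*(Pf)$ maps $L^2$ into $W^{1,2}$, so it is in
the Schatten class $\mathcal S_3$. Define
$$\Delta(\mu,P)={\det}_3(1-K)\,
\exp\Big(-\frac1{2\pi}\int\tr(P\,\p_\z G*P)\,d^2\z\Big).$$
We recall from \cite[Chapter 9]{Sim} that $\det_3(1-K)$ and
$\det_3(1-K)\,(1-K)^{-1}$ are entire in $K$, that $\det_3(1-K)\ne0$
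exactly when $1-K$ is invertible, and that
$d\log\det_3(1-K)=-\tr(K^2(1-K)^{-1}dK)$.

So $\Delta$ is holomorphic in $(\mu,P)$. If $\Delta\ne0$, then
$m=(1-K)^{-1}\I$ is the solution of
$$Xm=Pm,\qquad m\to\I\ \text{ as }|\z|\to\infty.$$
It is smooth, $\det m=1$ by Liouville's theorem, and $\Delta m$ is
holomorphic for all $(\mu,P)$. Conversely, if such an $m$ exists, then
$1-K$ is injective and $\Delta\ne0$. Put $V=\p_\z m\,m^{-1}$.

\begin{lem}\label{var}
Where $\Delta\ne0$, we have
$d\log\Delta(\d P)=-\frac1\pi\int\tr(\d P\,V)\,d^2\z$.
\end{lem}

\begin{proof}
Let $f=G*P$. The operator $(1-K)^{-1}G*$ inverts $X-P$. So the kernel of
$K^2(1-K)^{-1}G*=((1-K)^{-1}-1-K)G*$ is
$$\frac{m(\z)m(\z')^{-1}-\I-f(\z)+f(\z')}{\pi(W-W')}.$$
On the diagonal the numerator and its $\bar W$-derivative vanish. So the
kernel is continuous, with diagonal value $(V-\p_\z f)/\pi$. This gives
the variation of $\log\det_3$. The exponent in $\Delta$ has variation
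$-\frac1\pi\int\tr(\d P\,\p_\z f)$, because $\p_\z G$ is even.
\end{proof}

For $\mu=re^{i\o}$ let $P_H$ and $P_S$ be the Hermitian and
skew-Hermitian parts of $e^{-i\o}P$, and put
\begin{equation}\label{Lam}
\Lambda(\mu,P)=\int\frac{|P|^2-\Re(\bar\mu^2\tr P^2)}{2(1-r^4)}\,d^2\z
=\frac{\|P_H\|^2}{2(1+r^2)}+\frac{\|P_S\|^2}{2(1-r^2)}.
\end{equation}

\begin{prop}\label{limit}
Let $P(\mu)$ be a polynomial in $\mu$ with coefficients in $\cd$, and
define $\a_p$ by \eqref{alpha} with $P$ in place of $Q$. If
$\Delta(\mu_0,P(\mu_0))\ne0$ and $p=(t\xi(\mu_0),t)$, then
$$\lim_{t\to\infty}S(\a_p)=\Lambda(\mu_0,P(\mu_0))
-\pi\log|\Delta(\mu_0,P(\mu_0))|.$$
\end{prop}

\begin{proof}
Join $s=0$ to $s=1$ by a path in $\C$ that avoids the zeros of the entire
function $\Delta(\mu_0,sP(\mu_0))$. For $s$ on this path and $\mu$ in a
fixed disc about $\mu_0$, the solution $m$ for $sP(\mu)$ exists, and
$m(\z_0,\mu)$ solves $\bp m=s\a_pm$. The support of $\a_p$ lies within
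$O(1/t)$ of $\mu_0$. On a fixed annulus about $\mu_0$, $m(\z_0,\mu)$ is
holomorphic and equals $\I+O(1/t)$.

Let $\ti m$ equal $m$ inside the annulus, $\exp(\chi\log m)$ on it, and
$\I$ outside, where $\chi$ is a fixed cut-off. Then
$\Psi(s\a_p)=\ti m\,\Psi(\ti\a)$, where $\ti\a=-\ti m^{-1}\bp\ti m$ on
the annulus and $\ti\a=0$ elsewhere. Since $\ti\a=O(1/t)$ in every $C^k$,
we have $\Psi(\ti\a)=\I+O(1/t)$ in $C^1$. So on the support of $\a_p$,
\begin{align*}
\beta&=-\tfrac12t\k^2(\p_\z m-\bar\mu^2\p_{\bar\z}m)m^{-1}+O(1)\\
&=-\tfrac12t\k^2\big((1-|\mu|^4)V-\bar\mu^2sP\big)+O(1).
\end{align*}
Insert this in \eqref{dS} and use
$d^2\z_0=(\frac12t\k^2)^2(1-|\mu|^4)\,d^2\mu$. Uniformly along the path,
the derivative of $S(s\a_p)$ tends to
$$\Re\int\tr\Big(\dot sP\Big(V+
\frac{(sP)^*-\bar\mu_0^2sP}{1-|\mu_0|^4}\Big)\Big)d^2\z.$$
By Lemma \ref{var}, this is the derivative of
$\Lambda-\pi\log|\Delta|$.
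\end{proof}

Call $Q$ {\it real\/} if $Q=Q_0+\mu Q_1+\mu^2Q_0^*$ with $Q_1$ Hermitian.
The potential \eqref{Q} is real.

\begin{cor}\label{tube}
We have $|\Delta(\mu,P)|\le e^{\Lambda(\mu,P)/\pi}$, and $\Delta$ extends
to a holomorphic function on $\D\times L^2$. If $Q$ is real and its
coefficients lie in a bounded subset of $L^2$, then with $\d=1-|\mu|$,
\begin{equation}\label{tubeq}
|\Delta(\mu,Q(\mu)+P)|\le C\quad\text{for }\|P\|\le\d^{1/2}.
\end{equation}
So the $k$-th differential of $\Delta(\mu,\cdot)$ at $Q(\mu)$ has norm
$O(\d^{-k/2})$.
\end{cor}

\begin{proof}
The first bound follows from Proposition \ref{limit} and $S\ge0$. By
Cauchy's estimates, $\Delta(\mu,\cdot)$ is then Lipschitz on
$L^2$-bounded sets, locally uniformly in $\mu$, so it extends. The
skew-Hermitian part of $e^{-i\o}Q(\mu)$ is $1-r^2$ times that of
$e^{-i\o}Q_0$. So \eqref{Lam} gives \eqref{tubeq}.
\end{proof}

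\begin{lem}\label{stab}
The function $e^{-2S(\a)/\pi}$ is Lipschitz in the $L^2$ norm on
$L^2$-bounded sets.
\end{lem}

\begin{proof}
By \eqref{dS} and Lemma \ref{dir}, $S$ is continuous in the $L^4$ norm.
So we may assume that $\a$ has compact support in $\D\setminus\{0\}$.
Extend $\Psi(\a)$ to $\C$ by $\Psi(\mu)=(\Psi(1/\bar\mu)^*)^{-1}$. Then
$\bp\Psi=\hat\a\Psi$, where $\hat\a=\a$ in $\D$ and
$\hat\a(\mu)=\bar\mu^{-2}\a(1/\bar\mu)^*$ outside. Thus
$\Psi\Psi(\infty)^{-1}$ is the solution $m$ for the potential
$\hat\a\in\cd$ and spectral parameter $0$. Its $V$ equals $\beta$ in $\D$
and $\mu^{-2}\beta(1/\bar\mu)^*$ outside. Comparing \eqref{dS} with Lemma
\ref{var} along the segment from $0$ to $\a$, we get
$$2S(\a)=\|\a\|^2-\pi\log|\Delta(0,\hat\a)|.$$
Now use Corollary \ref{tube}.
\end{proof}

Let $J$ be a smooth Ward map of finite energy, and let
$Q=Q_0+\mu Q_1+\mu^2Q_0^*$ be its potential at $t=0$. Put
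$$\ell(\mu)=\int\Big(\tfrac12|Q_0|^2+\tfrac14\tr\,Q_1^2
+\mu\,\tr(Q_1Q_0^*)+\tfrac12\mu^2\tr\,(Q_0^*)^2\Big)d^2\z.$$
Since $q=\tr\,Q_1^2$, expanding \eqref{Lam} gives
\begin{equation}\label{ell}
\Re\ell(\mu)=\Lambda(\mu,Q(\mu))+\frac{\nu(\mu)}4\int q\,d^2\z.
\end{equation}
We define the {\it perturbation determinant\/} of $J$ by
$$a(\mu)=\Delta(\mu,Q(\mu))\,e^{-\ell(\mu)/\pi}.$$

\begin{prop}\label{aprop}
The function $a$ is holomorphic on $\D$, and $|a|\le1$. Moreover:
\begin{enumerate}
\item $\displaystyle\lim_{r\uparrow1}\frac{\log(1/|a(r)|)}{1-r}
=\frac1{16\pi}\big(\|A\|^2+\|B\|^2\big)$ at $t=0$. In particular
$a\not\equiv0$.
\item As $\tau\to\infty$, $U(\tau p)$ tends to $-\pi\log|a(\mu)|$ locally
in measure on the cone $|\z|<t$, where $\z/t=\xi(\mu)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\d=1-r$. By \eqref{Q}, $\|Q(r)\|=O(\d)$. Apply \eqref{tubeq} at
the zero potential to get
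$$\Delta(r,Q(r))=1-\frac1{2\pi}\int\tr\big(Q(r)\,\p_\z G*Q(r)\big)d^2\z
+O(\d^{3/2}).$$
The symbol of $\p_\z G*$ is $(e^{2i\varphi}-r^2)^{-1}$, where $\varphi$ is
the argument of the frequency. Its product with $\d$ is bounded and tends
to $0$ almost everywhere. So $\Delta(r,Q(r))=1+o(\d)$ by dominated
convergence. On the other hand, \eqref{Q}, \eqref{Lam} and \eqref{ell}
give $\Re\ell(r)=\d(\|A\|^2+\|B\|^2)/16+o(\d)$.

(2) Let $Q^\rho=\chi(\z/\rho)Q$, where $\chi$ is a real cut-off, and let
$\a_p^\rho$ be the corresponding form. By the argument for (1),
$\Delta(\mu,Q^\rho(\mu))\not\equiv0$. So Proposition \ref{limit} gives the
limit of $S(\a^\rho_{\tau p})$ for almost every $p$. By \eqref{jac},
$$\|\a_p-\a_p^\rho\|^2\le\int_{|\z'-\z|<t}
\frac{\sup_\mu|(Q-Q^\rho)(\z',\mu)|^2}{(1-|\z'-\z|^2/t^2)^{1/2}}\,d^2\z',$$
and similarly for $\|\a_p\|^2$. The weight has integral $2\pi t^2$ with
respect to $\z$. So on a compact subset of the cone, the mean of
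$\|\a_{\tau p}\|^2$ is bounded, and the mean of
$\|\a_{\tau p}-\a^\rho_{\tau p}\|^2$ tends to $0$ as $\rho\to\infty$, both
uniformly in $\tau$. Lemma \ref{stab} and Chebyshev's inequality now show
that $e^{-2S(\a_{\tau p})/\pi}$ tends in measure to
$|\Delta|^2e^{-2\Lambda/\pi}$, evaluated at $(\mu,Q(\mu))$. The second
term in Theorem \ref{ident} tends to $\frac14\nu(\mu)\int q$. So (2)
follows from \eqref{ell}.

Finally, $U\ge0$ implies $|a|\le1$.
\end{proof}

\section{Asymptotic distribution of the energy}

The canonical factorization of the bounded function $a$ reads
\begin{equation}\label{canon}
\log\frac1{|a(\mu)|}=\sum_jn_j\log\Big|\frac{1-\bar\mu_j\mu}{\mu-\mu_j}\Big|
+\int_\T\frac{1-|\mu|^2}{|\w-\mu|^2}\,d\fm(\w),
\end{equation}
where $\fm$ is the finite measure on $\bar\D$ given by
$$\fm=\sum_jn_j\nu(\mu_j)\,\d_{\xi_j}
+\log\frac1{|a(e^{i\o})|}\,\frac{d\o}{2\pi}+\sigma,$$
and $\sigma\ge0$ is singular on $\T$. For a map $f$ on space-time, let
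$e_t(f)$ be the measure $\frac12t^2|\nabla f(t\xi,t)|^2d^2\xi$ on the
plane of velocities.

We need the following description of linear waves (\cite{Fri},
\cite[Theorem 1.1]{CL}). Every linear wave $\phi$ of finite energy has a
{\it radiation field\/} $F\in L^2(\R\times\T)$ such that
\begin{equation}\label{lin}
\big\|\nabla\phi-|\z|^{-1/2}F\big(t-|\z|,\z/|\z|\big)\nabla(t-|\z|)\big\|
\to0\quad\text{as }t\to\infty.
\end{equation}
The Fourier transform of $F$ in its first variable is a weighted Fourier
transform of the data in polar coordinates, and every $F$ occurs. In
particular $e_t(\phi)$ tends to the absolutely continuous measure
$(\int|F(s,e^{i\o})|^2ds)\,d\o$ on $\T$.

\begin{thm}\label{dist}
Let $J$ be a smooth Ward map of finite energy. Then $\fm(\{\pm1\})=0$,
and as $t\to\infty$,
$$e_t(J)\ \longrightarrow\ \varpi=\frac{8\pi\,\fm}{1-(\Re\xi)^2}$$
against bounded continuous functions. If \eqref{weak} holds, then
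$\sigma=0$.
\end{thm}

\begin{proof}
Let $\langle A,B\rangle=\Re\tr(A^*B)$. From $A_v=B_x$ and
$A_x-B_u=[A,B]$ we see that the vector field
$$\cj=|A|^2\p_v+|B|^2\p_u-2\langle A,B\rangle\p_x$$
has zero divergence. By the Cauchy-Schwarz inequality it is causal and
future directed. So the integral $\Pi$ of $dt(\cj)=|A|^2+|B|^2$ is
conserved, and the part of $\Pi$ in $|\z|>t+\rho$ is at most its initial
part in $|\z|>\rho$.

Let $\tau\to\infty$ along any sequence. After passing to a subsequence,
the currents of the Ward maps $J(\tau p)$ converge weakly on $t\ge0$ to a
causal vector measure $\bar\cj$. It is supported in $|\z|\le t$ and has
zero divergence for $t>0$. By the conservation law, the integral of a
test function against a time slice is Lipschitz in $t$, uniformly in
$\tau$. So the slices converge for every $t>0$. In the variable
$\xi=\z/t$ we can write $dt(\bar\cj)=dt\otimes\varpi_t^+$, where
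$\varpi_t^+$ has mass $\Pi$ and is weakly continuous in $t$. We determine
$\varpi_t^+$ in three steps.

\smallskip
\noindent{\it Step 1.} The limit of $|J_x|^2$ is $du(\bar\cj)$. We claim
that
\begin{equation}\label{beta}
du(\bar\cj)=8\pi\,dt\otimes\fm.
\end{equation}
Let $\mathcal E=(t^2-|\z|^2)^{-1/2}$ in the forward cone and
$\mathcal E=0$ elsewhere. It is locally integrable, so by \eqref{U},
$U(\tau p)$ tends to $\frac18\mathcal E*du(\bar\cj)$ in $L^1_{\rm loc}$.
This limit vanishes outside the cone, and equals $-\pi\log|a(\mu)|$ inside
by Proposition \ref{aprop}. For $\xi=\xi(\mu)$ and $\xi'=\xi(\mu')$, an
elementary integration up to the first zero of the radicand gives
$$\int_0\frac{ds}{\sqrt{(1-s)^2-|\xi-s\xi'|^2}}=
\begin{cases}
\nu(\mu')^{-1}\log\big|(1-\bar\mu'\mu)/(\mu-\mu')\big|,&|\mu'|<1,\\
(1-|\mu|^2)/|\mu'-\mu|^2,&|\mu'|=1.
\end{cases}$$
So \eqref{canon} says that $-\log|a|=\mathcal E*(dt\otimes\fm)$ in the
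cone. Apply the wave operator to both expressions for the limit to get
\eqref{beta}.

\smallskip
\noindent{\it Step 2.} Let $Z$ be the cone $|\z|=t$ or one of the rays
$\z=t\xi_j$. In $t>0$ it is cut out by one or two smooth functions
$f=(f_i)$. Test the equation ${\rm div}\,\bar\cj=0$ with
$g\,f_i\,\chi(f/\e)$, where $g$ is a test function and $\chi$ is a
cut-off equal to $1$ near $0$. As $\e\to0$ the differential of this
function stays bounded, and tends to $g\,df_i$ on $Z$ and to $0$
elsewhere. So the restriction of $\bar\cj$ to $Z$ is tangent to $Z$. A
causal vector tangent to $Z$ at $p$ is a multiple of $p$. Hence
$$du(\bar\cj)=\frac ut\,dt(\bar\cj)=\frac{1-\Re\xi}2\,dt(\bar\cj)
\quad\text{on }Z.$$
The measure \eqref{beta} is carried by these sets $Z$. So $\fm(\{1\})=0$,
and
\begin{equation}\label{lower}
\varpi_t^+\ge\frac{16\pi\,\fm}{1-\Re\xi}
\end{equation}
for almost every $t$, and then for every $t>0$ by continuity.

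\smallskip
\noindent{\it Step 3.} The classical formula for the angular derivative
of a bounded holomorphic function \cite[Theorem 2]{AC} states that
$$\lim_{r\uparrow1}\frac{\log(1/|a(r)|)}{1-r}
=\sum_jn_j\frac{1-|\mu_j|^2}{|1-\mu_j|^2}+2\int_\T\frac{d\fm(\w)}{|1-\w|^2}.$$
The right side equals $\int(1-\Re\xi)^{-1}d\fm$. By Proposition
\ref{aprop} (1), the two sides of \eqref{lower} have the same mass $\Pi$.
So they are equal. The limit does not depend on the sequence, and taking
$t=1$ we conclude that the distribution of $|J_u|^2+|J_x|^2$ tends to
$16\pi\fm/(1-\Re\xi)$.

\smallskip
The map $J(x,-y,t)^{-1}$ is also a Ward map. Its potential $U$, and hence
its measure $\fm$, are those of $J$ reflected in $y$. Applying the above
to it, we find that $\fm(\{-1\})=0$ and that the distribution of
$|J_v|^2+|J_x|^2$ tends to $16\pi\fm/(1+\Re\xi)$. The sum of the two
densities is $2|\nabla J|^2$. This proves that $e_t(J)\to\varpi$.

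If \eqref{weak} holds, then the restriction of $\varpi$ to $\T$ is the
limit of $e_t(\phi)$, which is absolutely continuous. So $\sigma=0$.
\end{proof}

\section{Compactly supported data}

In this section and the next, the data are smooth, and $J=\I$, $J_t=0$ at
$t=0$ outside a compact subset of $|\z|<\rho_0$. Let $m(\z,\mu)$ and
$V(\z,\mu)$ be the functions of section 4 for the potential $Q(\mu)$. As
$|\mu|\to1$ the operator $X$ ceases to be elliptic. We get regularity up
to $\T$ from \eqref{tubeq} and the symmetries of the plane.

\begin{prop}\label{smooth}
The function $a$ is smooth on $\bar\D$, and $m$ is smooth on
$\C\times\{\mu\in\bar\D: a(\mu)\ne0\}$.
\end{prop}

\begin{proof}
For $g=(\o,h)\in\R\times\C$, the potential
$$Q^g(\z,\mu)=e^{-i\o}Q(e^{i\o}\z+h,e^{i\o}\mu)$$
is real and depends smoothly on $g$. Let $f(\mu)=\Delta(\mu,Q(\mu))$. A
change of variables shows that $\Delta(\mu,Q^g(\mu))=f(e^{i\o}\mu)$, and
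that $Q^g$ has $V^g(\z,\mu)=e^{i\o}V(e^{i\o}\z+h,e^{i\o}\mu)$. By Lemma
\ref{var}, $fV$ represents $-\pi\,d\Delta$, so it is holomorphic on $\D$.

By Corollary \ref{tube} and the chain rule, the derivatives of order $k$
in $g$ of $\Delta$ and of $d\Delta$ at $Q^g(r)$ are $O(\d^{-k/2})$ and
$O(\d^{-(k+1)/2})$, where $\d=1-r$. A rotation of $\mu$ alone is a joint
rotation followed by a rotation of $\z$. So for every $k$, $s$, and every
disc $\mathcal B$ in the $\z$-plane,
$$|\p_\o^kf(re^{i\o})|\le C\d^{-k/2},\qquad
\|\p_\o^k(fV)(\cdot,re^{i\o})\|_{W^{s,2}(\mathcal B)}\le C\d^{-(k+s+1)/2}.$$
Take $r=1-1/l$. Then the $l$-th Taylor coefficients of $f$ and of $fV$ are
$O(l^{-k/2})$ and $O(l^{(s+1-k)/2})$. As $k$ is arbitrary, $f$ and $fV$ are
smooth up to $\T$. So $a$ is smooth, and $V$ is smooth where $a\ne0$.

Since $\p_\z m=Vm$ and $\p_{\bar\z}m=(Q+\mu^2V)m$, the function
$\hat m=m(\z,\mu)m(0,\mu)^{-1}$ is smooth where $a\ne0$. For $\mu\in\D$,
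the map $z\mapsto\rho_0(z+\mu^2/z)$ sends $|z|\ge1$ conformally onto the
image of $|\z|\ge\rho_0$ in the $W$-plane, where $m$ is holomorphic. So
the mean of $m$ over the circle $|\z|=\rho_0$ is $\I$. Thus
$m(0,\mu)^{-1}$ is the mean of $\hat m$. It is smooth and has determinant
$1$, so $m$ is smooth.
\end{proof}

For $|W|>2\rho_0$ we have $m(\z,\mu)=M(\mu,W)$, where
\begin{equation}\label{M}
M(\mu,W)=\I+\frac1\pi\int\frac{(Qm)(\z',\mu)}{W-W(\z')}\,d^2\z'.
\end{equation}
Where $a\ne0$, this is a smooth function of $(\mu,1/W)$, holomorphic for
$\mu\in\D$, and equal to $\I$ at $1/W=0$. For $\mu\in\T$, the vector field
$i\bar\mu X$ is real and tangent to the lines $W=\mu s$, $s\in\R$, and
$i\bar\mu Q$ is skew-Hermitian. So
\begin{equation}\label{H}
m^*m=H(\mu,W/\mu)\quad\text{for }\mu\in\T,\ a(\mu)\ne0,
\end{equation}
where $H(\mu,s)$ is smooth and equals $M^*M$ for $|s|>2\rho_0$.

The data are of {\it Gevrey class $2$\/} if their derivatives of order $k$
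are bounded by $C^{k+1}(k!)^2$. This class contains cut-off functions.

\begin{prop}\label{finite}
If $a$ has no zero of infinite order on $\T$, then it has finitely many
zeros in $\bar\D$ and $\sigma=0$. This is always the case for data of
Gevrey class $2$.
\end{prop}

\begin{proof}
Near a zero $\w$ of finite order $k$ we have
$a(\mu)=(\mu-\w)^k(c+o(1))$ with $c\ne0$, so the zero is isolated. The
measure $\sigma$ is carried by the zeros on $\T$, and an atom at $\w$
would give $|a(r\w)|\le e^{-c/(1-r)}$. This proves the first claim.

For Gevrey data, the $k$-th Fourier coefficient of
$\o\mapsto Q^\o=Q^{(\o,0)}$ has $L^2$ norm $O(e^{-c\sqrt{|k|}})$. Let
$Q_l^\o$ be the partial sum over $|k|\le l$. It is entire in $\o$, and it
is a real potential for real $\o$. If $c'>0$ is small and
$|\Im\o|\le c'l^{-1/2}$, then
$$\|Q_l^\o-Q_l^{\Re\o}\|\le C|\Im\o|\sum_{|k|\le l}
|k|\,e^{(c'-c)\sqrt{|k|}}\le l^{-1/2}.$$
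Let $r=1-1/l$. By \eqref{tubeq}, $\Delta(r,Q_l^\o(r))$ is bounded in this
strip, so its $l$-th Fourier coefficient is $O(e^{-c'\sqrt l})$. For real
$\o$ it differs from $f(re^{i\o})$ by
$O(l^{1/2}\|Q^\o-Q_l^\o\|)$. So the Taylor coefficients of $f$ are
$O(e^{-c''\sqrt l})$, and $|f^{(k)}|\le C^{k+1}(2k)!$ on $\bar\D$.

If $f$ vanished to infinite order at $\w\in\T$, Taylor's formula would give
$$|f(\mu)|\le\inf_kC^{k+1}k!\,|\mu-\w|^k\le Ce^{-c/|\mu-\w|}.$$
Then $\log|f|$ would not be integrable on $\T$, which is impossible since
$f\not\equiv0$.
\end{proof}

\section{Solitons and radiation}

We now describe $J$ near every velocity outside the set
$$\Sigma=\{\w\in\T:a(\w)=0\}\cup\{\pm1\}.$$
This set is closed, has measure zero, and carries $\sigma$. We make no
attempt to describe $J$ near $\Sigma$. The energy that goes there is known
from Theorem \ref{dist}.

\begin{prop}\label{sol}
Let $\mu_0\in\D$ and $\xi_0=\xi(\mu_0)$. There is a Ward soliton $J^0$,
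equal to $\I$ if $a(\mu_0)\ne0$, whose extended solution has poles only at
$\mu_0$ and $1/\bar\mu_0$, such that:
\begin{enumerate}
\item For each $\d>0$ there is $C$ with
$|\nabla J^0|\le C(|t|+|\z|)^{-2}$ whenever $|\z-t\xi_0|\ge\d|t|+C$.
\item For some $\d>0$,
$\|\nabla J-\nabla J^0\|_{L^2(|\z-t\xi_0|\le\d t)}=O(1/t)$ as $t\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n_0\ge0$ be the order of $a$ at $\mu_0$. By Theorem \ref{poisson},
$m_p=\Psi_p^{-1}m(\z_0,\mu)$ solves the Lax pair of $J$. It is holomorphic
in a punctured neighborhood of $\mu_0$, with a pole of order at most
$n_0$. On an annulus $\ca$ about a small circle $\Gamma$ centered at
$\mu_0$, factor $m_p=f\psi$ by Corollary \ref{fact}. Then
$\psi=f^{-1}m_p$ continues inside $\Gamma$, and by reflection in $\T$ it is
rational, with poles only at $\mu_0$ and $1/\bar\mu_0$. It does not depend
on $\Gamma$, and $\psi=\I$ if $n_0=0$.

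As in \cite[Theorem 6.5]{DT}, $\psi$ is an extended solution. Indeed,
$\Omega_k=\psi L_k(\psi^{-1})$ is holomorphic outside $\Gamma$, and inside
it equals $f^{-1}\cl_kf$, which is holomorphic too. So \eqref{real}
applies. Let $J^0=\psi(-1)^{-1}$.

(1) Choose $\Gamma$ so small that $|\xi(\mu)-\xi_0|\le\d/2$ on $\ca$ and
inside it. For these $\mu$ and for $p$ as in (1), $|\z_0|$ and
$|W_p(\mu)|$ are at least $c(|t|+|\z|)$. So $\a_p=0$ there, $\Psi_p$ is
holomorphic inside $\Gamma$, and $\psi=\cu(M(\mu,W_p))$. By \eqref{M},
$M(\mu,W_p)=\I+O((|t|+|\z|)^{-1})$ on $\ca$, with gradient
$O((|t|+|\z|)^{-2})$. Since $\cu$ is smooth, the same bounds hold for
$\psi$ on $\ca$ and for $J^0$. In particular $J^0$ has finite energy.

(2) Fix $\Gamma$. If $\d$ is small, $t$ is large and $|\z-t\xi_0|\le\d t$,
then $\a_p$ is supported in the hole of $\ca$, and $|W_p|\ge ct$ on $\ca$.
There we have $\Psi_p^{-1}M=f\psi$, that is,
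$$\psi M^{-1}\psi^{-1}=f^{-1}(\psi\Psi_p)^{-1}.$$
So $(\psi\Psi_p)^{-1}=\cu(\psi M^{-1}\psi^{-1})$. Also $J=\Psi_p(-1)$ by
Theorem \ref{poisson}, since $|\z+t|>\rho_0$. Hence
$$J=J^0\cdot\big(\cu(\psi M^{-1}\psi^{-1})(-1)\big)^{-1}.$$
Apply the maximum principle to $\psi$ times the $n_0$-th power of the
Blaschke factor at $\mu_0$. This shows that $\psi$, and so $\psi^{-1}$, is
bounded on $\ca$ uniformly in $p$. Since $M=\I+O(1/t)$ and
$\nabla M=O(t^{-2})$, we get
$$|\nabla J-\nabla J^0|\le Ct^{-1}\big(|\nabla J^0|
+\sup\nolimits_\ca|\nabla\psi|\big)+Ct^{-2}.$$
It remains to bound $\sup_\ca|\nabla\psi|$ in $L^2$ uniformly in $t$. As a
function of $\mu$, $\nabla\psi$ lies in a fixed finite dimensional space of
rational functions. So it suffices to bound $\|\nabla\psi(\mu)\|$ for
finitely many $\mu\in\ca$. For such $\mu$, the Lax pair of $J^0$ bounds
$\|X\psi\|$ and $\|L_2\psi\|$ by $CE(J^0)^{1/2}$. The spatial gradient of
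$\psi$ is in $L^2$ by (1), and $X$ is elliptic. So Plancherel's theorem
bounds the spatial gradient, and then $L_2\psi$ bounds $\psi_t$.
\end{proof}

\begin{prop}\label{rad}
There is an $su(n)$-valued linear wave $\phi$ of finite energy such that
every point of $\T\setminus\Sigma$ has a neighborhood $O$ in $\C$ with
$\|\nabla J-\nabla\phi\|_{L^2(tO)}\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
By Theorem \ref{poisson}, $J=\I$ for $|\z|\ge t+\rho_0$. Write
$\z=(t-s)\w$, where $s\ge-\rho_0$ and $\w$ lies in a compact arc of
$\T\setminus\Sigma$. Put
$$\varrho=s+2\rho_0,\qquad h=1/\varrho,\qquad\e=(\varrho/t)^{1/2},\qquad
\mu=\w\,\frac{1+i\e k}{1-i\e k}.$$
The disc $\bar\D$ corresponds to the half plane $\Im k\ge0$ together with
$\infty$, and
\begin{equation}\label{Wk}
W_p(\mu)=-\frac{2\w}{h(1-i\e k)^2}
\Big(2k^2+(1-2\rho_0h)(1-\e^2k^2)\Big),\qquad|1-2\rho_0h|\le1.
\end{equation}
If $k_0\ge2$ and $\e\le1/(2k_0)$, then $|W_p|\ge\varrho k_0^2/2$ for
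$|k|\ge k_0$. Fix a compact neighborhood of the arc in $\bar\D$ that
contains neither $\pm1$ nor a zero of $a$. Choose $k_0$ so large that, for
$|k|\ge k_0$, we have $|W_p|>2\rho_0$ and $|M(\mu,W_p)-\I|<1/2$ on this
neighborhood. Then $\a_p=0$ for $|k|\ge k_0$. Next choose
$\e_0\le1/(2k_0)$ so small that, for $\e\le\e_0$, the half disc
$|k|\le2k_0$ is mapped into the neighborhood.

Let $\ti m$ equal $m(\z_0,\mu)$ for $|k|\le k_0$,
$\exp(\chi(k)\log M(\mu,W_p))$ for $k_0\le|k|\le2k_0$, and $\I$ for
$|k|\ge2k_0$, where $\chi$ is a fixed cut-off. Up to a constant unitary
factor $\Psi_p=\ti mY$, where
$$\p_{\bar k}Y=\ti\a Y,\qquad Y^*\ti HY=\I\ \text{ for real }k,\qquad
Y(\infty)=\I.$$
Here $\ti\a=-\ti m^{-1}\p_{\bar k}\ti m$ on $k_0\le|k|\le2k_0$, $\ti\a=0$
elsewhere, and $\ti H=\ti m^*\ti m$.

By \eqref{M}, \eqref{H} and \eqref{Wk}, the pair $(\ti\a,\ti H)$ is smooth
in $k$ and in $(\e,h,\w)$ for $0\le\e\le\e_0$ and $0\le h\le1/\rho_0$, and
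it equals $(0,\I)$ at $h=0$. To check this near $h=0$, note that the
bracket in \eqref{Wk} is at least $1/2$ for real $|k|\le2k_0$ and small
$h$. So there $\ti H$ is built from $M$, and $1/W_p$ is $h$ times a smooth
function. By Lemma \ref{dir}, $Y$ is smooth in all variables up to
$k=\infty$, and $Y=\I$ at $h=0$.

The points $\mu=\pm1$ correspond to values $k_\pm$ with $|k_\pm|>2k_0$,
and $1/k_\pm$ is $\e$ times a smooth function of $\w$. So Theorem
\ref{poisson} gives
$$J=Y(k_-)Y(k_+)^{-1}=\I+\e h\,f(\e,h,\w),\qquad\e h=(t\varrho)^{-1/2},$$
with $f$ smooth. Hence in the region $\e\le\e_0$ we have
$|\nabla J|\le Ct^{-1/2}\varrho^{-3/2}$, and for fixed $(s,\w)$,
$$t^{1/2}\nabla J\to F(s,\w)\nabla s,\qquad
F=\p_s\big(\varrho^{-1/2}f(0,1/\varrho,\w)\big).$$
This defines $F$ for $\w\notin\Sigma$, with $F=0$ for $s<-\rho_0$. It has
values in $su(n)$ since $J\to\I$, and it is in $L^2(\R\times\T)$ by Fatou's
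lemma. Let $\phi$ be the linear wave with radiation field $F$. The claim
follows from \eqref{lin} and dominated convergence.
\end{proof}

Let $J_j$ be the soliton attached to $\mu_j$ by Proposition \ref{sol}.

\begin{thm}\label{main}
For smooth compactly supported data, $E(J_j)=E_j$, $E(\phi)=E_{\rm rad}$,
and for every $N$,
$$\lim_{t\to\infty}\tfrac12\Big\|\nabla J-\sum_{j\le N}\nabla J_j
-\nabla\phi\Big\|^2=\sum_{j>N}E_j+E_{\rm sing}.$$
If $\sigma=0$, the right side tends to $0$ as $N\to\infty$. If
$\sigma\ne0$, then \eqref{weak} fails for every linear wave.
\end{thm}

\begin{proof}
By Proposition \ref{sol} (1), $e_t(J_j)\to E(J_j)\d_{\xi_j}$. Proposition
\ref{sol} (2) and Theorem \ref{dist} then give
$E(J_j)=\varpi(\{\xi_j\})=E_j$. The limit of $e_t(\phi)$ is absolutely
continuous on $\T$, and by Proposition \ref{rad} it agrees with $\varpi$ on
$\T\setminus\Sigma$. So $E(\phi)=E_{\rm rad}$ and
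$\varpi(\Sigma)=E_{\rm sing}$.

The measures $e_t(J-\sum_{j\le N}J_j-\phi)$ are tight. Let $\varpi'$ be any
limit point. It is supported in $\bar\D$. By Proposition \ref{sol} it equals
$\sum_{j>N}E_j\d_{\xi_j}$ on $\D$, and by Proposition \ref{rad} it vanishes
on $\T\setminus\Sigma$. The limits of $e_t(J_j)$ and $e_t(\phi)$ give no
mass to the closed set $\Sigma$. Apply the triangle inequality in $L^2$,
with continuous weights that decrease to the indicator function of
$\Sigma$, to get $\varpi'(\Sigma)=\varpi(\Sigma)$. So every limit point has
mass $\sum_{j>N}E_j+E_{\rm sing}$. The last claim is part of Theorem
\ref{dist}.
\end{proof}

Combining this with Proposition \ref{finite}, we get

\begin{cor}\label{gev}
For all compactly supported data of Gevrey class $2$, there are finitely
many Ward solitons $J_1,\dots,J_N$ and a linear wave $\phi$ such that
$$\Big\|\nabla J(t)-\sum_{j=1}^N\nabla J_j(t)-\nabla\phi(t)\Big\|\to0
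\quad\text{as }t\to\infty.$$
\end{cor}

\section{Ward solitons of infinite order}

Dai and Terng let finitely many poles coalesce at a point of $\D$. In this
section we let $N$ poles approach a point of $\T$ at distance about $c/N$,
and let $N\to\infty$. The limit is easiest to describe by invariant
subspaces.

Let $b$ be a scalar inner function that is holomorphic near $\mu=\pm1$, and
let $\ck=H^2\ominus bH^2$. We use three standard facts \cite{Nik}.
\begin{itemize}
\item The functions in $\ck$ continue holomorphically across the arcs where
$b$ does. Evaluation at such a point $z$ is bounded, with kernel
$k_z=(1-\overline{b(z)}b(\mu))/(1-\bar z\mu)$.
\item The compression of multiplication by $\mu$ to $\ck$ has as its
spectrum the zeros of $b$ together with the singularities of $b$ on $\T$.
\item A closed subspace of $H^2\oplus H^2$ of full rank that is invariant
under multiplication by $\mu$ equals $\Theta(H^2\oplus H^2)$ for a
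$2\times2$ inner function $\Theta$. Its orthogonal complement has
reproducing kernel $(\I-\Theta(\mu)\Theta(z)^*)/(1-\bar z\mu)$.
\end{itemize}

We apply the last fact to
$$\cm_p=\{(f_1,f_2)\in H^2\oplus H^2:\ f_2-W_pf_1\in bH^2\}.$$
This subspace is generated by the columns of
$\left(\begin{smallmatrix}1&0\\W_p&b\end{smallmatrix}\right)$, so
$\det\Theta$ is a constant multiple of $b$. Let $T$ be the operator on $\ck$
that multiplies by $\overline{W_p}$ and projects to $H^2$. It is linear in
$(\z,\bar\z,t)$, and
$$\cm_p^\perp=\{(-Tk,k):k\in\ck\}.$$
The columns of $(\Theta-\Theta(0))/\mu$ lie in $\cm_p^\perp$, so $\Theta$ is
holomorphic near $\pm1$. Normalize it by $\Theta(1)=\I$. Define
${\rm ev}_\mu:\ck\to\C^2$ by ${\rm ev}_\mu k=(-(Tk)(\mu),k(\mu))$. Computing
the reproducing kernel of $\cm_p^\perp$ in two ways gives
\begin{equation}\label{Theta}
\Theta(p,\mu)=\I-(1-\mu)\,{\rm ev}_\mu\,(1+T^*T)^{-1}\,{\rm ev}_1^*.
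\end{equation}

\begin{prop}\label{Jb}
$J_b(p)=\Theta(p,-1)$ is a real analytic solution of \eqref{ward} with
values in $U(2)$ and with constant determinant.
\end{prop}

\begin{proof}
By \eqref{Theta}, $\Theta$ is real analytic in $p$, both with values in
$H^2$ and for $\mu$ near $\pm1$. The vector fields $L_k$ annihilate $W_p$,
and their coefficients are polynomials in $\mu$. Applying $L_k$ to the
relation that defines $\cm_p$, we see that the columns of $L_k\Theta$ lie in
$\cm_p$. So $\Omega_k=\Theta^{-1}L_k\Theta$ is in $H^2$, and it satisfies
\eqref{real}. Thus $\Theta^{-1}$ is an extended solution.
\end{proof}

We multiply $J_b$ by a constant scalar to get a map into $SU(2)$.

\begin{thm}\label{counter}
Let $\w\in\T\setminus\{\pm1\}$, $c>0$, and
$$b(\mu)=\exp\Big(-c\,\frac{\w+\mu}{\w-\mu}\Big).$$
Then $J_b$ is a real analytic Ward map with
$0<E(J_b)\le8\pi c/(\Im\w)^2$, and
$$e_t(J_b)\to E(J_b)\,\d_\w\quad\text{as }t\to\infty.$$
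So $E(J_b)=E_{\rm sing}$, and \eqref{weak} fails for every linear wave.
\end{thm}

\begin{proof}
{\it Finite Blaschke products.} Let $b'$ be a Blaschke product with simple
zeros $z_1,\dots,z_N$. Then $\cm_p$ consists of the pairs whose value at each
$z_k$ lies on the line through $(1,w_k)$, where $w_k=W_p(z_k)$. For arbitrary
$(w_1,\dots,w_N)\in(\C P^1)^N$, these conditions define a subspace of
codimension $N$ that varies smoothly. So $J_{b'}=f(w_1,\dots,w_N)$ with $f$
smooth on $(\C P^1)^N$. By the chain rule, $\nabla J_{b'}$ is a sum of $N$
terms, and the $k$-th is $O((1+|\z-t\xi(z_k)|)^{-2})$. Let $t\to\infty$. By
dominated convergence, $E(J_{b'})$ is the sum of the energies of the maps
$f(\infty,\dots,w_k,\dots,\infty)$.

For the $k$-th of these maps, $\Theta={\rm diag}(b'/b_k,1)(\pi+b_k\pi^\perp)$,
where $b'$ and its Blaschke factor $b_k$ at $z_k$ are normalized at $\mu=1$.
Here $\pi$ is the projection onto the line through $(1,c_kw_k)$ for a
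constant $c_k\ne0$. So this map is a constant multiple of a $1$-soliton of
degree one. By \eqref{one},
$$E(J_{b'})=\sum_{k=1}^N\frac{8\pi\,\nu(z_k)}{1-(\Re\xi(z_k))^2}.$$

{\it The energy of $J_b$ is finite.} For large $N$ let
$$b^N(\mu)=\prod_{k=1}^N\frac{r_k-\bar\w\mu}{1-r_k\bar\w\mu},\qquad
r_k=1-\frac cN-\frac k{N^3}.$$
The $k$-th factor equals $1-(1-r_k)(1+\bar\w\mu)/(1-r_k\bar\w\mu)$. So
$b^N\to b$ locally uniformly on $\C\setminus\{\w\}$, and
$E(J_{b^N})\to8\pi c/(\Im\w)^2$. The projections of $H^2$ onto the spaces
$\ck$ converge strongly, and the kernels $k_{\pm1}$ converge in $H^2$. Extend
$T$ by zero on $bH^2$. Then $T$, $T^*$ and $(1+T^*T)^{-1}$ converge strongly,
and \eqref{Theta} shows that $J_{b^N}\to J_b$ pointwise. The integral of
$|\nabla J|^2$ over a time slab is weakly lower semicontinuous, and the
energy is conserved. Hence $E(J_b)\le8\pi c/(\Im\w)^2$.

{\it The energy is positive.} If $J_b$ were constant, then $X\Theta=0$. For
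$\mu\in\D$ the function $\Theta$ is bounded, so it would be independent of
$\z$ by Liouville's theorem. But at $t=0$ the pair $(1,0)$ lies in $\cm_p$
for $\z=0$ and not for $\z=1$, because $b$ does not divide $1+\mu^2$.

{\it Concentration.} At $p=(t\xi,t)$ we have $T=tT_\xi$, and the spectrum of
$T_\xi$ is the single point $\overline{W_{(\xi,1)}(\w)}$. Now
$W_{(\xi,1)}(\w)=2\w(\Re(\xi\bar\w)-1)$, so $T_\xi$ is invertible for $\xi$
near any point of $\bar\D\setminus\{\w\}$. For such $\xi$, formula
\eqref{Theta} reads
$$\Theta(p,-1)=\I-2\,e_{-1}\,(t^{-2}+T_\xi^*T_\xi)^{-1}\,e_1^*,\qquad
e_zk=\big(-(T_\xi k)(z),\ t^{-1}k(z)\big).$$
This is a smooth function of $(1/t,\xi)$ up to $1/t=0$. Its value at $1/t=0$
does not depend on $\xi$, because
$T_\xi(T_\xi^*T_\xi)^{-1}T_\xi^*=1$. Hence $\nabla J_b=O(t^{-2})$ there, and
the measure $\varpi$ of Theorem \ref{dist} vanishes on
$\bar\D\setminus\{\w\}$. Since it has mass $E(J_b)$, it equals
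$E(J_b)\d_\w$. So $\sigma\ne0$, and \eqref{weak} fails.
\end{proof}

\end{document}
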